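\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[a4paper,margin=20ex]{geometry}

\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\osc}{osc}

\newtheorem*{defin}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Higher regularity modulo finitely many functions]{Higher regularity modulo finitely many functions for nonlocal equations with measurable coefficients}
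\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of nonlinear nonlocal equations of order $2s$ with merely measurable coefficients gain any amount of differentiability below $2s$, modulo a finite-dimensional space of functions. This space takes over the role of the Taylor polynomials, and one space serves all points, all scales, all solutions and all smooth nonlinearities. For linear equations we obtain corresponding Calder\'on-Zygmund estimates up to the boundary of an arbitrary bounded open set. For VMO coefficients and $s>1/2$, we show that the differentiability threshold $\min\{2s,1\}$ of the existing theory is removed by a single local change of variables.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $s\in(0,1)$, $n>2s$, and let $\Omega\subset\R^n$ be a bounded open set. The subject of this paper is the equation
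\begin{equation}\label{eq}
L_A^\Phi u=f\ \text{ in }\Omega,\qquad\text{where formally}\quad L_A^\Phi u(x)=p.v.\int_{\R^n}\frac{A(x,y)}{|x-y|^{n+2s}}\Phi(u(x)-u(y))\,dy .
\end{equation}
For $\Lambda\ge1$, the class $\mathcal L_0(\Lambda)$ consists of the measurable coefficients $A$ with
$$\Lambda^{-1}\le A(x,y)=A(y,x)\le\Lambda\quad\text{for almost all }x,y\in\R^n .$$
The nonlinearity is a Borel function $\Phi:\R\to\R$ with
\begin{equation}\label{Phi1}
\Phi(0)=0,\qquad \Lambda^{-1}\le \Phi(\xi)/\xi\le\Lambda\quad\text{for }\xi\neq0 .
\end{equation}
We also ask for an expansion at the origin: for some integer $m\ge2$, some $\Gamma\ge1$ and some $c_1,\dots,c_{m-1}\in[-\Gamma,\Gamma]$,
\begin{equation}\label{Phi2}
\Big|\Phi(\xi)-\sum_{k=1}^{m-1}c_k\xi^k\Big|\le\Gamma|\xi|^m\quad\text{for all }\xi\in\R .
\end{equation}
Given \eqref{Phi1}, this holds as soon as $\Phi$ is $C^m$ near $0$. If $\Phi(\xi)=\xi$, we write $L_A$ for the operator. We denote by $W^{s,2}_0(U)$ the space of functions in $W^{s,2}(\R^n)$ that vanish almost everywhere outside of $U$.

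\begin{defin}
Let $f\in L^{2n/(n+2s)}_{loc}(\Omega)$. A function $u\in W^{s,2}(\R^n)$ is a weak solution of \eqref{eq} if
\begin{equation}\label{weak}
\int_{\R^n}\int_{\R^n}\frac{A(x,y)}{|x-y|^{n+2s}}\Phi(u(x)-u(y))(\varphi(x)-\varphi(y))\,dydx=\int_\Omega f\varphi\,dx
\end{equation}
for all $\varphi\in W^{s,2}(\R^n)$ with compact support in $\Omega$. For $f\in L^2(\Omega)$, we say that $u$ solves the Dirichlet problem with datum $f$ if $u\in W_0^{s,2}(\Omega)$ and \eqref{weak} holds for all $\varphi\in W_0^{s,2}(\Omega)$.
\end{defin}

Only one of our results needs more than measurability of $A$, namely the following condition from \cite{NowakVMO}.

\begin{defin}
The coefficient $A$ is VMO in $\Omega$ if for every $\delta>0$ there is $R>0$ with the following property. Whenever two balls $B',B''$ of equal radius lie in a common ball $B\Subset\Omega$ of radius at most $R$, the mean oscillation of $A$ over $B'\times B''$ is at most $\delta$.
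\end{defin}

\subsection{Main results}
If $A$ is constant and $\Phi$ is linear, then $f\in L^q$ implies $u\in C^t_{loc}$ for $0<t<2s-n/q$. In other words, on every ball of radius $r$ the solution is within $Cr^t$ of a polynomial of degree at most one. For measurable coefficients this is false. Our first theorem shows that it becomes true again, with the same range of $t$, once the polynomials are replaced by another finite-dimensional space.

\begin{thm}\label{main1}
Let $\Omega'\Subset\Omega$ be open, $q\in(\frac n{2s},\infty]$ and $0<t<2s-\frac nq$. There are integers $N$ and $m$, depending only on $n,s,\Lambda,q,t$, such that for every $A\in\mathcal L_0(\Lambda)$ there is a vector space $\F$ of H\"older continuous functions with $\dim\F\le N$ and with the following property.

Let $\Phi$ satisfy \eqref{Phi1} and \eqref{Phi2}, let $f\in L^q(\Omega)$ and let $u$ be a weak solution of \eqref{eq}. Then for every $x_0\in\Omega'$ and every $0<r\le r_0:=\operatorname{dist}(\Omega',\partial\Omega)/10$, there is $v\in\F$ such that
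\begin{equation}\label{mainest}
\|u-v\|_{L^\infty(B_r(x_0))}\le Cr^t ,
\end{equation}
and more generally $\|u-v\|_{L^\infty(B_\rho(x_0))}\le Cr^t(\rho/r)^{2s}$ for all $\rho\in[r,r_0]$. The constant $C$ depends only on $n,s,\Lambda,q,t,\Gamma,\Omega',\Omega$ and an upper bound for $\|u\|_{W^{s,2}(\R^n)}+\|f\|_{L^q(\Omega)}$.
\end{thm}

The space $\F$ is chosen before $\Phi$, $f$, $u$, $x_0$ and $r$. Thus, up to order $t$, all the irregularity that a measurable coefficient can create is already present in finitely many functions. Such a statement fails for the unit ball of $C^\alpha$ whenever $\alpha<t$, as one sees from $N+1$ disjoint bumps in $B_r(x_0)$. The space $\F$ is built from finitely many solutions of the linear equation with bounded data, by repeatedly multiplying differences and solving the linear equation again, see \eqref{trees}.

For the Sobolev scale, given a vector space $\F$ of functions and an open set $U$, we put
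$$[u]_{W^{t,p}_\F(U)}:=\bigg(\int_0^1\int_U\ \inf_{v\in\F}\int_{U\cap B_r(x)}|u-v|^p\,dy\ dx\,\frac{dr}{r^{1+n+tp}}\bigg)^{1/p}.$$
If $\F$ consists of the constants and $t<1$, or of the affine functions and $1<t<2$, this is the description of $W^{t,p}$ by local approximation, see \cite{Dorronsoro}.

\begin{thm}\label{main2}
Let $0<t<2s$. There is $N=N(n,s,\Lambda,t)$ such that for every bounded open set $\Omega$ and every $A\in\mathcal L_0(\Lambda)$, there are functions $g_1,\dots,g_N$ with $|g_i|\le1$ and with the following property. Let $F_i$ solve the Dirichlet problem for $L_A$ with datum $g_i$, let $\F:=\operatorname{span}\{F_1,\dots,F_N\}$, and let $p\in[2,\infty)$ and $f\in L^p(\Omega)$.
\begin{enumerate}[label=(\roman*)]
\item The solution $u$ of the Dirichlet problem for $L_A$ with datum $f$ satisfies
$$[u]_{W^{t,p}_\F(\R^n)}\le C\|f\|_{L^p(\Omega)}.$$
\item For every open set $\Omega'\Subset\Omega$, every weak solution $u$ of $L_Au=f$ in $\Omega$ satisfies
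$$[u]_{W^{t,p}_\F(\Omega')}\le C\big(\|u\|_{W^{s,2}(\R^n)}+\|f\|_{L^p(\Omega)}\big).$$
\end{enumerate}
Here $C$ depends only on $n,s,\Lambda,t,p,\Omega$ and, in (ii), on $\Omega'$.
\end{thm}

Part (i) includes the balls that meet $\partial\Omega$, although nothing is assumed about the boundary.

For VMO coefficients, differentiability of every order $t<\min\{2s,1\}$ is available from \cite{NowakVMO,NowakImp}, and in those works this threshold is expected to be sharp. Our third theorem shows that the restriction $t<1$ is only a matter of coordinates.

\begin{thm}\label{main3}
Let $s>1/2$, let $A\in\mathcal L_0(\Lambda)$ be VMO in $\Omega$ and let $z\in\Omega$. There are a ball $B_*\Subset\Omega$ with center $z$ and a map $X=(X_1,\dots,X_n)$ with $L_AX_i=0$ in $B_*$ such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item $X$ maps $B_*$ homeomorphically onto an open set, and both $X$ and $X^{-1}$ are H\"older continuous with every exponent less than one.
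\item Let $\Phi$ satisfy \eqref{Phi2} with $m=2$, and assume that its difference quotients lie in $[\Lambda^{-1},\Lambda]$. If $U\subset B_*$ is open, $p\in(\frac n{2s},\infty)$ and $u$ is a weak solution of $L_A^\Phi u=f$ in $U$, then
$$f\in L^p_{loc}(U)\implies u\circ X^{-1}\in W^{t,p}_{loc}(X(U))\quad\text{for every }t<2s .$$
\end{enumerate}
\end{thm}

In particular, for locally bounded $f$ we get $u\circ X^{-1}\in C^{1,\gamma}_{loc}$ for all $\gamma<2s-1$. After a cutoff, this applies to the components of any other such chart. Hence a VMO coefficient equips $\Omega$ with a $C^{1,\gamma}$ atlas in which all these solutions are of class $C^{1,\gamma}$.

Finally, the range of $t$ in Theorem \ref{main1} is optimal in the following sense.

\begin{prop}\label{sharp}
(i) For $t>2s-n/q$, the estimate \eqref{mainest} fails for every finite-dimensional space $\F$, already if $A\equiv1$ and $\Phi$ is linear.

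(ii) Let $n\ge2$, $\Lambda>1$ and $q=\infty$. Then the least $N$ for which Theorem \ref{main1} holds tends to infinity as $t\uparrow2s$, and the theorem is false for $t=2s$.
\end{prop}

\begin{rem}\normalfont
Our results have the following limitations. The function $v$ in Theorem \ref{main1} may depend on $r$ and not only on $x_0$. Nonlinearities that are merely Lipschitz at the origin are not covered. For measurable coefficients we treat the Sobolev scale only in the linear case. We do not decide the endpoint $t=2s-n/q$ for finite $q$.
\end{rem}

\subsection{Local elliptic equations with measurable coefficients}
For $\dv(B\nabla u)=f$ with measurable uniformly elliptic $B$, the examples of Meyers \cite{Meyers} exclude a Schauder or Calder\'on-Zygmund theory in the classical spaces. The idea of measuring regularity against special solutions instead of polynomials is due to Avellaneda and Lin \cite{AL} for periodic coefficients. Owhadi and Zhang \cite{OZ} obtained second derivatives in harmonic coordinates under a Cordes-type condition. In multiscale numerics, the dependence of all solutions on a few global fields is used as a hypothesis, see \cite{EH}. Without such conditions, the solutions on a given ball can be approximated by finite-dimensional spaces \cite{BL}, and these can be found by random sampling \cite{BS}. However, the spaces in \cite{BL,BS} depend on the ball, and their dimension grows with the accuracy. At large scales, the solutions of a given polynomial growth form a finite-dimensional space by \cite{CM,Li}. All of these results concern linear equations.

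\subsection{Previous results}
For general $A\in\mathcal L_0(\Lambda)$, solutions are H\"older continuous with a small exponent \cite{Kassmann,DKP} and belong to $W^{s+\varepsilon,2+\varepsilon}_{loc}$ for a small $\varepsilon>0$ \cite{KMS,Schikorra}. Balci, Diening, Kassmann and Lee \cite{BDKL} showed that the gain is limited, by constructing coefficients for which $|x|^{-\delta}x_1$ is a solution.

Larger gains have been obtained under further assumptions on $A$. Mengesha, Schikorra and Yeepo \cite{MSY} reached every $t<\min\{2s,1\}$ for H\"older continuous coefficients. The starting point of the present paper is the work of Nowak \cite{NowakVMO}, who treated \eqref{eq} with VMO coefficients and Lipschitz monotone $\Phi$ in a range of $t$ that depends on the integrability. For linear equations he then reached every $t<\min\{2s,1\}$ in \cite{NowakImp}, and \cite{DN} extends the theory to the fractional $p$-Laplacian. The gradient estimates in \cite{KNS,FR} assume H\"older-type conditions on the coefficient. At the boundary, Ros-Oton and Serra \cite{RS} proved expansions of every order below $2s$ in terms of $\operatorname{dist}(\cdot,\partial\Omega)^s$, for stable operators and bounded data in $C^{1,1}$ domains. Theorem \ref{main2}(i) is a counterpart of this for arbitrary coefficients and domains.

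To our knowledge, no estimate of order close to $2s$ was known for general measurable coefficients, and none of order above one was known for general VMO coefficients.

\subsection{Approach}
With no continuity of $A$ at hand, there is no frozen equation to compare with. We start from the dual problem instead. For $d(y)=\max\{|y-x_0|,r\}$ and any $\eta>0$, we prove the Rellich-type inequality
$$\|d^{n/2}\psi\|_{L^2}\le Cr^{-\eta}\Big(\|d^{n/2+2s}L_A\psi\|_{L^2}+\max_{1\le i\le N}\Big|\int g_i\psi\,dy\Big|\Big),$$
with the same $g_i$ for all $x_0$ and $r$. A determinant argument in the spirit of \cite{CM,Li} shows that, without the last term, the inequality can fail only in a bounded number of directions. These directions depend on $x_0$ and $r$. A random multiscale series detects them with high probability, and $N$ independent copies detect them for all balls at once. This use of oversampling is borrowed from randomized linear algebra \cite{HMT}. Theorem \ref{main2} follows by duality.

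For Theorem \ref{main1}, we enlarge the space by iterated integrals of products, as in the theories of regularity structures and paracontrolled distributions \cite{Hairer,GIP}. The difficulty is that an approximation on $B_r$ has coefficients of size a negative power of $r$. Inserting it into $\Phi$ multiplies this loss, so that the obvious iteration diverges. We therefore split $u$ into the increments of its approximations at different radii, and keep only those products for which the product of the radii is not too small. The loss then no longer multiplies, and the De Giorgi-Nash-Moser exponent gives a fixed gain in each step.

For Theorem \ref{main3}, we show that on every small ball the harmonic replacement of the identity is close to the identity after an affine transformation, in analogy with \cite{CN}. An excess decay argument as in \cite{AL} then applies.

\subsection{Outline of the paper}
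Section \ref{prelim} collects known estimates. The Rellich-type inequality is proved in section \ref{rellich}, the nonlinear iteration is carried out in section \ref{nonlin}, and the coordinates $X$ are constructed in section \ref{coord}. In section \ref{proofs} we deduce the results stated above.

\subsection{Some definitions and notation}
All statements are compatible with rescaling, so from now on we assume that $\Omega\subset B_1$. For a ball $B=B_\sigma(z)$ we write $\lambda B:=B_{\lambda\sigma}(z)$. We set
$$Dw(x,y):=w(x)-w(y),\quad d\nu:=\frac{dxdy}{|x-y|^{n+2s}},\quad [w]:=\|Dw\|_{L^2(\nu)},\quad \E(w,\varphi):=\int A\,Dw\,D\varphi\,d\nu .$$
Let $\mathcal W$ be the space of all $w\in W^{s,2}_{loc}(\R^n)$ with $\int|w|(1+|y|)^{-n-2s}dy<\infty$. For $w\in\mathcal W$ and $H\in L^2(\nu)$, we say that $L_Aw=f+\dv_AH$ in $U$ if
$$\E(w,\varphi)=\int f\varphi\,dx+\int A\,H\,D\varphi\,d\nu\quad\text{for all }\varphi\in W_0^{s,2}(U).$$
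The size and the residual of $w\in\mathcal W$ on $B=B_\sigma(z)$ are
\begin{align*}
S(w;B)&:=\Big(\dashint_Bw^2\,dy\Big)^{1/2}+\sigma^{2s}\int_{\R^n\setminus B}\frac{|w(y)|}{|y-z|^{n+2s}}\,dy,\\
\Res(w;B)&:=\sigma^{s-n/2}\sup\big\{\E(w,\varphi)\ \big|\ \varphi\in W_0^{s,2}(B\cap\Omega),\ [\varphi]\le1\big\}.
\end{align*}
If $B'\subset B$ are balls of comparable radii, then $S(w;B')\le CS(w;B)$, and the same is true for $\Res$.

Given $\Omega'\Subset\Omega$ and $r_0$ as in Theorem \ref{main1}, let $\Omega''$ be the open $4r_0$-neighbourhood of $\Omega'$. We fix a smooth function $0\le\chi\le1$ that equals one on the $5r_0$-neighbourhood of $\Omega'$ and is supported in the $6r_0$-neighbourhood. Constants $C$ may change from line to line. In sections \ref{prelim}--\ref{nonlin} they depend on $A$ only through $\Lambda$.

\section{Some preliminary estimates}\label{prelim}

We use the fractional Sobolev inequality \cite{Hitch}, the fractional Poincar\'e inequality on cubes, and the fractional Hardy inequality \cite{FS}
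\begin{equation}\label{Hardy}
\big\||\cdot-z|^{-s}\varphi\big\|_{L^2(\R^n)}\le C[\varphi],\qquad\varphi\in W^{s,2}(\R^n).
\end{equation}
In particular, $\|\varphi\|_{L^2(B_\sigma(z))}\le C\sigma^s[\varphi]$. Let $B$ be a ball of radius $\sigma$. By the Lax-Milgram theorem, every $w\in\mathcal W$ splits as
\begin{equation}\label{split}
\begin{gathered}
w=h+w_0,\qquad L_Ah=0\text{ in }B\cap\Omega,\qquad w_0\in W_0^{s,2}(B\cap\Omega),\\
S(w_0;B)+\sigma^{s-n/2}[w_0]\le C\Res(w;B).
\end{gathered}
\end{equation}
If $L_Aw=f$ in $B\cap\Omega$ and $q\ge\frac{2n}{n+2s}$, then the Sobolev inequality gives
\begin{equation}\label{resf}
\Res(w;B)\le C\sigma^{2s-n/q}\|f\|_{L^q(B\cap\Omega)} .
\end{equation}
Since $n>2s$, this covers all $q>\frac n{2s}$. Moreover, $1-\chi$ vanishes within distance $r_0$ of $\Omega''$. Hence for every $w\in W^{s,2}(\R^n)$,
\begin{equation}\label{cut}
L_A(\chi w-w)=f_0\text{ in }\Omega''\quad\text{with}\quad\|f_0\|_{L^\infty}\le C\|w\|_{L^2(\R^n)} .
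\end{equation}

The next theorem combines the local boundedness, H\"older and Caccioppoli estimates of \cite[Theorems 1.1, 1.2 and 1.4]{DKP}. For their formulation for functions with finite tails, see \cite{KKP}.

\begin{thm}\label{DG}
There is $\alpha_0=\alpha_0(n,s,\Lambda)\in(0,s)$ such that the following holds for $A\in\mathcal L_0(\Lambda^2)$, $h\in\mathcal W$ and every ball $B$ of radius $\sigma$. If $L_Ah=0$ in $B$, then
$$\|h\|_{L^\infty(\frac12B)}+\sigma^{\alpha_0}[h]_{C^{\alpha_0}(\frac12B)}+\sigma^{s-n/2}[h]_{W^{s,2}(\frac12B)}\le CS(h;B).$$
The bound for the first term also holds if $h\ge0$ is only a weak subsolution in $B$.
\end{thm}

\begin{lem}\label{Lp}
Let $p\in[2,\infty)$ and let $B$ be any ball of radius $\sigma$. If $w\in W_0^{s,2}(\Omega)$ and $L_Aw=f$ in $B\cap\Omega$, then
$$\Big(\dashint_{\frac12B}|w|^p\,dy\Big)^{1/p}\le CS(w;B)+C\sigma^{2s-n/p}\|f\|_{L^p(B\cap\Omega)} .$$
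\end{lem}

\begin{proof}
Split $w$ as in \eqref{split}. Let $G(\xi):=\xi\min\{|\xi|,k\}^{p-2}$ and $\widetilde G(\xi):=\int_0^\xi\sqrt{G'}$. Then $Dw_0\,DG(w_0)\ge(D\widetilde G(w_0))^2$ and $|G(\xi)|^{p/(p-1)}\le\xi G(\xi)\le C\widetilde G(\xi)^2$. Testing $L_Aw_0=f$ with $G(w_0)$ gives
$$\int w_0G(w_0)\,dy\le C\sigma^{2s}\|f\|_{L^p(B\cap\Omega)}\Big(\int w_0G(w_0)\,dy\Big)^{1-1/p}.$$
Letting $k\to\infty$, we obtain $\|w_0\|_{L^p}\le C\sigma^{2s}\|f\|_{L^p(B\cap\Omega)}$.

Next, let $\Theta(\xi):=\sqrt{\xi^2+\varepsilon^2}-\varepsilon$ and $0\le\varphi\in C_c^\infty(B)$. Then $\varphi\Theta'(h)\in W_0^{s,2}(B\cap\Omega)$, and convexity gives $\E(\Theta(h),\varphi)\le\E(h,\varphi\Theta'(h))=0$. Letting $\varepsilon\to0$, we see that $|h|$ is a subsolution in all of $B$. The claim follows from Theorem \ref{DG}, \eqref{split} and \eqref{resf}.
\end{proof}

\section{A Rellich-type inequality with finitely many observations}\label{rellich}

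This section is devoted to the following approximation result.

\begin{prop}\label{key}
Let $\eta\in(0,1)$. There are $N$ and $C$, depending only on $n,s,\Lambda,\eta$, such that for every $A\in\mathcal L_0(\Lambda)$ there are functions $g_1,\dots,g_N$ with $|g_i|\le1$ and with the following property. Let $F=(F_1,\dots,F_N)$ be the solutions of the Dirichlet problems for $L_A$ with data $g_i$. Suppose that $x_0\in B_2$, $r\in(0,1]$ and $w\in W_0^{s,2}(\Omega)$ satisfy
$$\Res(w;B_\rho(x_0))\le M\rho^{2s}\quad\text{for all }\rho\ge r .$$
Then there is $a\in\R^N$ with $|a|\le Cr^{-\eta}M$ and
$$S(w-a\cdot F;B_\rho(x_0))\le Cr^{-\eta}M\rho^{2s}\quad\text{for all }\rho\ge r .$$
\end{prop}

Put $\gamma:=\eta/6$. We call $(x_0,r)$ a lattice pair if $r=2^{-k}$ with $k\in\mathbb N_0$ and $x_0\in B_2\cap r\mathbb Z^n$. For such a pair we set
$$K:=k+2,\qquad\rho_j:=2^jr,\qquad B^j:=B_{\rho_j}(x_0),\qquad d(y):=\max\{|y-x_0|,r\},$$
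so that $\Omega\subset B^K$. Let $\mathcal D$ be the space of all solutions $\psi$ of the Dirichlet problem for $L_A$ with some datum $\phi\in L^2(\Omega)$. On $\mathcal D$ we consider the increasing sequence of quadratic forms
$$I_j(\psi):=\int_{B^j}\psi^2d^{\,n-\gamma}\,dy+\int_\Omega\phi^2d^{\,n+4s-\gamma}\,dy,\qquad0\le j\le K .$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{L1}
\|\psi\|_{L^1(B^j)}^2\le C\rho_j^\gamma I_j(\psi).
\end{equation}
Testing the equation with $\psi$ and using \eqref{Hardy} gives $[\psi]\le C\|d^s\phi\|_{L^2}$. Since $d\ge r$, it follows that
\begin{equation}\label{I0}
r^{n+2s-\gamma}[\psi]^2+I_0(\psi)\le C\int_\Omega\phi^2d^{\,n+4s-\gamma}\,dy .
\end{equation}
In particular, $\mathcal D$ is a Hilbert space with norm $I_0^{1/2}$.

\subsection{Passing from one scale to the next}
Let $0\le\zeta_j\le1$ vanish in $\frac14B^j$, equal one outside of $\frac12B^j$ and satisfy $|\nabla\zeta_j|\le C/\rho_j$.

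\begin{lem}\label{cacc}
For $\psi\in\mathcal D$ and $0\le j\le K$, we have $\rho_j^{n+2s-\gamma}[\zeta_j\psi]^2\le CI_j(\psi)$.
\end{lem}

\begin{proof}
We drop the index $j$ and put $Z:=[\zeta\psi]$ and $P:=(\rho^{\gamma-n-2s}I(\psi))^{1/2}$. Integrating the identity $(D(\zeta\psi))^2=D\psi\,D(\zeta^2\psi)+(D\zeta)^2\psi(x)\psi(y)$ gives
$$\Lambda^{-1}Z^2\le\int\phi\,\zeta^2\psi\,dy+\Lambda\int(D\zeta)^2|\psi(x)\psi(y)|\,d\nu .$$
On the support of $\zeta$ we have $d\ge\rho/4$. Hence by \eqref{Hardy}, the first term is at most $C\|\zeta d^s\phi\|_{L^2}Z\le CPZ$. By symmetry, three kinds of pairs $(x,y)$ have to be considered in the second term.

Pairs with $x,y\in B\setminus\frac18B$ contribute at most $C\rho^{-2s}\int_{B\setminus\frac18B}\psi^2\,dy\le CP^2$.

If $x\in\frac18B$, $y\in B$ and $D\zeta\neq0$, then $|x-y|\ge\rho/8$. By \eqref{L1}, these pairs contribute at most $C\rho^{-n-2s}\|\psi\|_{L^1(B)}^2\le CP^2$.

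If $y\notin B$ and $D\zeta\ne0$, then $x\in\frac12B$. By \eqref{L1} and \eqref{Hardy}, these pairs contribute at most
$$C\|\psi\|_{L^1(B)}\int_{\R^n\setminus B}\frac{|\zeta\psi|}{|y-x_0|^{n+2s}}\,dy\le C\|\psi\|_{L^1(B)}\,\rho^{-n/2-s}Z\le CPZ .$$
Altogether $Z^2\le C(PZ+P^2)$, so that $Z\le CP$.
\end{proof}

\begin{lem}\label{step}
There are $l,m_0\in\mathbb N$ and $C_0\ge2$, depending only on $n,s,\Lambda,\gamma$, and for $0\le j<K$ a family $\mathcal C_j$ of at most $m_0$ dyadic cubes of sidelength $2^{-l}\rho_j$, such that for all $\psi\in\mathcal D$
\begin{align}
I_{j+1}(\psi)&\le C_0I_j(\psi),\label{step1}\\
I_{j+1}(\psi)&\le2^\gamma I_j(\psi)+Cr^{-\gamma}\sum_{Q\in\mathcal C_j}\Big(\int_Q\psi\,dy\Big)^2 .\label{step2}
\end{align}
\end{lem}

\begin{proof}
We have $I_{j+1}(\psi)-I_j(\psi)\le(2\rho_j)^{n-\gamma}\int_{B^{j+1}\setminus B^j}(\zeta_j\psi)^2dy$. Thus \eqref{step1} follows from \eqref{Hardy} and Lemma \ref{cacc}.

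Let $2^{-l}\sqrt n\le1/2$ and let $\mathcal C_j$ consist of the dyadic cubes of sidelength $2^{-l}\rho_j$ that meet $B^{j+1}\setminus B^j$. On each of them $\zeta_j=1$, so the Poincar\'e inequality gives
$$\int_Q\psi^2dy\le C(2^{-l}\rho_j)^{2s}[\zeta_j\psi]_{W^{s,2}(Q)}^2+|Q|^{-1}\Big(\int_Q\psi\,dy\Big)^2 .$$
Summing over $Q$ and using Lemma \ref{cacc}, we obtain \eqref{step2} with $1+C'2^{-2sl}$ in place of $2^\gamma$, where $C'$ does not depend on $l$. It remains to take $l$ large.
\end{proof}

\subsection{Counting the exceptional directions}
Let $\lambda:=2^{2\gamma K+1}$, so that $\lambda\le Cr^{-2\gamma}$. By \eqref{step1}, $I_K$ is a bounded form on $\mathcal D$. The spectral theorem gives a decomposition $\mathcal D=V\oplus V'$, orthogonal for both $I_0$ and $I_K$, such that
$$I_K\ge\lambda I_0\ \text{ on }V,\qquad I_K\le\lambda I_0\ \text{ on }V'.$$

\begin{lem}\label{count}
We have $\dim V\le m_1:=\gamma^{-1}m_0\log_2C_0$. Moreover,
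\begin{equation}\label{seen}
I_K(\psi)\le Cr^{-2\gamma}\sum_{j=0}^{K-1}\sum_{Q\in\mathcal C_j}\Big(\int_Q\psi\,dy\Big)^2\quad\text{for all }\psi\in V .
\end{equation}
\end{lem}

\begin{proof}
Restrict all forms to a subspace of $V$ of finite dimension $e$. By Lemma \ref{step} and the min-max principle, all eigenvalues of $I_{j+1}$ with respect to $I_j$ are at most $C_0$, and at most $m_0$ of them exceed $2^\gamma$. Therefore
$$2^{2\gamma Ke}\le\frac{\det I_K}{\det I_0}=\prod_{j=0}^{K-1}\frac{\det I_{j+1}}{\det I_j}\le\big(2^{\gamma e}C_0^{m_0}\big)^K ,$$
which gives $e\le m_1$. For \eqref{seen}, iterate \eqref{step2} and use that $2^{\gamma K}I_0\le\frac12I_K$ on $V$.
\end{proof}

\subsection{Random observations}
The bound $m_1$ does not depend on $r$. This allows us to treat all lattice pairs with the same observations.

\begin{lem}\label{obs}
There are $N=N(n,s,\Lambda,\gamma)$ and functions $g_1,\dots,g_N$ with $|g_i|\le1$ such that for every lattice pair and every $\psi\in\mathcal D$,
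\begin{equation}\label{Rellich}
I_K(\psi)^{1/2}\le Cr^{-5\gamma}\Big(\|d^{\,n/2+2s}\phi\|_{L^2(\Omega)}+\max_{i}\Big|\int g_i\psi\,dy\Big|\Big).
\end{equation}
\end{lem}

\begin{proof}
To the dyadic cubes $Q$ of sidelength at most one we attach independent random variables $\xi_Q$, uniformly distributed in $[-\frac12,\frac12]$. Let
$$g:=\sum_{i=0}^\infty(1+i)^{-2}\sum_{Q\text{ of sidelength }2^{-i}}\xi_Q\mathbf 1_Q .$$
Then $|g|\le1$. Let $g_1,\dots,g_N$ be independent copies of $g$.

Fix a lattice pair and $\psi\in V$ with $I_K(\psi)=1$. The sum in \eqref{seen} has at most $m_0K$ terms, and its cubes have sidelength at least $2^{-k-l}$. Hence for one of these cubes, the coefficient of $\xi_Q$ in $\int g\psi\,dy$ has modulus at least $cr^\gamma K^{-1/2}(1+k+l)^{-2}\ge c_0r^{2\gamma}$. Put $\vartheta:=c_0r^{3\gamma}/8$. Conditioning on all other variables, we get $\mathbb P(|\int g\psi\,dy|\le2\vartheta)\le r^\gamma/2$, and so
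$$\mathbb P\Big(\max_i\Big|\int g_i\psi\,dy\Big|\le2\vartheta\Big)\le2^{-N}r^{\gamma N}.$$
By \eqref{L1}, we have $|\int g_i\psi\,dy|\le C_1I_K(\psi)^{1/2}$ on $\mathcal D$. By Lemma \ref{count}, the unit sphere of $(V,I_K^{1/2})$ has a $\vartheta/C_1$-net with at most $Cr^{-3\gamma m_1}$ points. Thus, outside of an event of probability $C2^{-N}r^{\gamma N-3\gamma m_1}$,
\begin{equation}\label{detect}
\max_i\Big|\int g_i\psi\,dy\Big|\ge\vartheta I_K(\psi)^{1/2}\quad\text{for all }\psi\in V .
\end{equation}
There are at most $C2^{kn}$ lattice pairs with $r=2^{-k}$. The probability that \eqref{detect} fails for some lattice pair is therefore at most $C2^{-N}\sum_{k\ge0}2^{-k(\gamma N-3\gamma m_1-n)}$. This is less than one if $N$ is large, and we fix a realization for which \eqref{detect} always holds.

Now write $\psi\in\mathcal D$ as $\psi_1+\psi_2$ with $\psi_1\in V$ and $\psi_2\in V'$. By \eqref{I0},
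$$I_K(\psi_2)^{1/2}\le(\lambda I_0(\psi))^{1/2}\le Cr^{-2\gamma}\|d^{\,n/2+2s}\phi\|_{L^2}.$$
By \eqref{detect}, we have $\vartheta I_K(\psi_1)^{1/2}\le\max_i|\int g_i\psi\,dy|+C_1I_K(\psi_2)^{1/2}$. These two bounds give \eqref{Rellich}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
There is a lattice pair $(x',r')$ with $r/2<r'\le r$ and $|x'-x_0|\le\sqrt nr'$. Passing to it changes the hypothesis and the conclusion only by constants, so we may assume that $(x_0,r)$ is a lattice pair. For $\psi\in\mathcal D$ we decompose
$$\psi=(1-\zeta_0)\psi+\sum_{j=0}^{K-1}(\zeta_j-\zeta_{j+1})\psi+\zeta_K\psi .$$
The summands vanish outside of $B^0\cap\Omega$, $B^j\cap\Omega$ and $B^K\cap\Omega$, respectively. By Lemma \ref{cacc} and \eqref{I0},
$$\Big|\int_\Omega w\phi\,dy\Big|=|\E(w,\psi)|\le C\sum_{j=0}^K\rho_j^{n/2-s}M\rho_j^{2s}\,\rho_j^{-(n+2s-\gamma)/2}I_K(\psi)^{1/2}\le CMI_K(\psi)^{1/2}.$$
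Since $\int g_i\psi\,dy=\E(F_i,\psi)=\int F_i\phi\,dy$, Lemma \ref{obs} yields
$$\Big|\int_\Omega w\phi\,dy\Big|\le Cr^{-5\gamma}M\Big(\|d^{\,n/2+2s}\phi\|_{L^2}+\Big|\int_\Omega F\phi\,dy\Big|\Big)\quad\text{for all }\phi\in L^2(\Omega).$$
By the Hahn-Banach theorem in $L^2(\Omega)\times\R^N$, there are $h\in L^2(\Omega)$ and $a\in\R^N$ with
$$w=d^{\,n/2+2s}h+a\cdot F\ \text{ in }\Omega,\qquad\|h\|_{L^2}+|a|\le Cr^{-5\gamma}M .$$
Since $w-a\cdot F$ vanishes outside of $\Omega$, its $L^2$ average over $B_\rho(x_0)$ is at most $Cr^{-5\gamma}M\rho^{2s}$ for every $\rho\ge r$. Finally, we split the tail in $S$ into dyadic annuli. Each annulus contributes at most $Cr^{-5\gamma}M\rho^{2s}$, and at most $C\log(2/r)\le Cr^{-\gamma}$ of them meet $\Omega$.
\end{proof}

\section{Nonlinear expansions}\label{nonlin}

\subsection{An algebra of fluxes}
Let $q>\frac n{2s}$ and fix $\alpha\in(0,\alpha_0)$ with $\alpha\le2s-n/q$. For a function $H$ on $\R^{2n}$ and a ball $B$ of radius $\rho$, we define
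\begin{gather*}
|H|_B:=\|H\|_{L^\infty(B\times B)}+\rho^{s-n/2}\|H\|_{L^2(B\times B,\nu)},\\
\|H\|_B:=\sup_{B_\sigma(z)\subset B}\Big(\frac\rho\sigma\Big)^\alpha|H|_{B_\sigma(z)},\qquad
\Res^*(w;B):=\sup_{B_\sigma(z)\subset B}\Big(\frac\rho\sigma\Big)^\alpha\Res(w;B_\sigma(z)),\\
\|H\|_Y:=\|H\|_{L^\infty}+\|H\|_{L^2(\nu)}+\sup_{\sigma,z}\sigma^{-\alpha}|H|_{B_\sigma(z)} .
\end{gather*}
The norms $\|\cdot\|_B$ and $\|\cdot\|_Y$ are monotone in $|H|$ and dominate the corresponding supremum norms. Hence they are submultiplicative. Also, $\|H\|_B\le\rho^\alpha\|H\|_Y$. The next two lemmas hold for all $A\in\mathcal L_0(\Lambda^2)$.

\begin{lem}\label{morrey}
Let $w\in\mathcal W$ and let $B$ be a ball of radius $\rho$.
\begin{enumerate}[label=(\roman*)]
\item If $4B\subset\Omega$, then $\|Dw\|_B\le C\big(S(w;4B)+\Res^*(w;4B)\big)$.
\item If $B\subset\Omega$ and $L_Aw=f+\dv_AH$ in $B$, then
$$\Res^*(w;B)\le C\rho^{2s-n/q}\|f\|_{L^q(B)}+C\sum_{j\ge1}2^{-2sj}\|H\|_{2^jB}.$$
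\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $M$ be the sum on the right-hand side and put $\Exc(w;B'):=\inf_{c\in\R}S(w-c;B')$. Let $L_Ah=0$ in a ball $B'$. We subtract from $h$ its value at the center, use the H\"older estimate of Theorem \ref{DG} in $\frac12B'$, and recall that $\alpha_0<2s$. This gives $\Exc(h;\kappa B')\le C\kappa^{\alpha_0}\Exc(h;B')$ for $\kappa\le\frac12$. By \eqref{split}, for a fixed small $\kappa$ and all $B'\subset\Omega$ we get
$$\Exc(w;\kappa B')\le\tfrac12\kappa^\alpha\Exc(w;B')+C\Res(w;B').$$
Iterating from $B_{2\rho}(z)$ yields $\Exc(w;B_\sigma(z))\le CM(\sigma/\rho)^\alpha$ for $z\in B$ and $\sigma\le2\rho$. By Campanato's theorem, $[w]_{C^\alpha(B)}\le CM\rho^{-\alpha}$. By \eqref{split} and Theorem \ref{DG}, for $B_\sigma(z)\subset B$ we also have
$$\sigma^{s-n/2}[w]_{W^{s,2}(B_\sigma(z))}\le C\Exc(w;B_{2\sigma}(z))+C\Res(w;B_{2\sigma}(z))\le CM(\sigma/\rho)^\alpha .$$

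(ii) The contribution of $f$ is bounded by \eqref{resf}. Let $B'=B_\sigma(z)\subset B$ and $\varphi\in W_0^{s,2}(B')$, so that $\|\varphi\|_{L^1}\le C\sigma^{n/2+s}[\varphi]$. We use the Cauchy-Schwarz inequality on $2B'\times2B'$. In all remaining pairs with $D\varphi\ne0$, one point lies in $B'$ and the other one in some $2^{j+1}B'\setminus2^jB'$ with $j\ge1$, and there we use the supremum of $|H|$. This gives
$$\sigma^{s-n/2}\Big|\int A\,H\,D\varphi\,d\nu\Big|\le C[\varphi]\sum_{j\ge1}2^{-2sj}|H|_{2^jB'} .$$
Since $2^jB'\subset2^jB$, we have $|H|_{2^jB'}\le(\sigma/\rho)^\alpha\|H\|_{2^jB}$.
\end{proof}

\begin{lem}\label{global}
If $w\in W^{s,2}(\R^n)$ satisfies $L_Aw=f+\dv_AH$ in every open set $U\Subset\Omega$, then
$$\|D(\chi w)\|_Y\le C\big(\|w\|_{W^{s,2}(\R^n)}+\|f\|_{L^q(\Omega)}+\|H\|_Y\big).$$
\end{lem}

\begin{proof}
Let $B$ have radius $r_0/2$ and center in $\operatorname{supp}\chi$. By Lemma \ref{morrey}, the right-hand side bounds $\|Dw\|_B$, and hence also $\|w\|_{L^\infty(B)}$. Every ball $B'$ of radius $\sigma\le r_0/4$ that meets $\operatorname{supp}\chi$ lies in such a ball $B$. On $B'\times B'$ we use $|D(\chi w)|\le|Dw|+\|w\|_{L^\infty(B)}|D\chi|$ together with $|D\chi|_{B'}\le C\sigma$. All remaining terms in $\|D(\chi w)\|_Y$ are at most $C(\|\chi w\|_{L^\infty}+[\chi w])$.
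\end{proof}

Now fix $A\in\mathcal L_0(\Lambda)$. For $\|H\|_Y<\infty$ we define $TH:=\chi w$, where $w\in W_0^{s,2}(\Omega)$ solves $L_Aw=\dv_AH$ in $\Omega$. The operator $T$ is linear. By Lemma \ref{global} and \eqref{cut},
\begin{equation}\label{T}
L_A(TH)=f_H+\dv_AH\ \text{ in }\Omega'',\qquad\|D(TH)\|_Y+\|f_H\|_{L^\infty}\le C\|H\|_Y .
\end{equation}

\subsection{The iteration}
Let $q$ and $t$ be as in Theorem \ref{main1}. We fix
$$\alpha:=\tfrac12\min\{\alpha_0,t\},\qquad\beta:=\tfrac12\Big(t+2s-\frac nq\Big),\qquad\eta:=\frac{\alpha(\beta-t)}8,\qquad\tau:=2s-\eta,$$
and an integer $m\ge2$ with $m\alpha\ge2s$. Then
\begin{equation}\label{param}
2\alpha\le t,\qquad t+4\eta\le\beta\le\min\{\tau,2s-n/q\}.
\end{equation}
Let $F$ be given by Proposition \ref{key} for this $\eta$. We define $\mathcal G_0:=\{0\}$ and
\begin{equation}\label{trees}
\mathcal G_{j+1}:=\operatorname{span}\Big(\{\chi F_i\}_i\cup\big\{T(Dv_1\cdots Dv_k)\ \big|\ 2\le k<m,\ v_1,\dots,v_k\in\mathcal G_j\big\}\Big).
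\end{equation}
By induction, $\|Dv\|_Y<\infty$ for all $v\in\mathcal G_j$. By multilinearity, $\dim\mathcal G_j$ is bounded in terms of $j,n,s,\Lambda,q,t$.

Let $\Phi,f,u$ be as in Theorem \ref{main1} and put $\widetilde u:=\chi u$. For the rest of this section, constants may depend on the quantities listed in that theorem. By symmetry, $u$ solves the linear equation with datum $f$ and coefficient
$$A\,\frac{\Phi(Du)-\Phi(-Du)}{2Du}\in\mathcal L_0(\Lambda^2),$$
where the quotient is read as $1$ if $Du=0$. Thus Lemma \ref{global} gives $\|D\widetilde u\|_Y\le C$.

For test functions in $W_0^{s,2}(\Omega'')$, replacing $u$ by $\widetilde u$ in \eqref{weak} only affects pairs with $|x-y|\ge r_0$. Since $u$ is bounded in $\Omega''$, this changes $f$ by a bounded function. We insert \eqref{Phi2} and divide by $c_1\ge\Lambda^{-1}$ to obtain
\begin{equation}\label{expand}
L_A\widetilde u=\widetilde f+\dv_A\Big(\sum_{k=2}^{m-1}\widetilde c_k(D\widetilde u)^k+H_0\Big)\quad\text{in }\Omega'',
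\end{equation}
where $\|\widetilde f\|_{L^q(\Omega'')}+|\widetilde c_k|\le C$ and $|H_0|\le C|D\widetilde u|^m$.

Fix $x_0\in\Omega'$. We set
$$\N_\rho(H):=\|H\|_{B_\rho(x_0)}\ \text{ for }0<\rho<1,\qquad\N_1(H):=\|H\|_Y,\qquad\omega(\xi):=\xi^\alpha+\xi^\tau .$$
Each $\N_\rho$ is submultiplicative, and $\rho^{-\alpha}\N_\rho(H)$ is nondecreasing in $\rho\in(0,1]$. We say that a space $\mathcal G$ \emph{approximates to order $b$} if for every $r\in(0,1]$ there is $v\in\mathcal G$ with
\begin{equation}\label{Pb}
\N_\rho(D(\widetilde u-v))\le Cr^b\omega(\rho/r)\quad\text{for all }\rho\in(0,1],
\end{equation}
where $C$ does not depend on $x_0$, $r$ or $\rho$. Since $\N_\rho(D\widetilde u)\le C\rho^\alpha$, the space $\mathcal G_0$ approximates to order $\alpha$.

\begin{prop}\label{improve}
If $\mathcal G_j$ approximates to order $b\in[\alpha,t]$, then $\mathcal G_{j+1}$ approximates to order $b+\eta$.
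\end{prop}

\begin{proof}
For $r\ge r_0$ we can take $v=0$, so let $r<r_0$.

\emph{Step 1: Truncated products.} Let $\theta:=\frac{\tau-2\alpha}{\tau-\alpha}\in(0,1)$. Choose $J\in\mathbb N_0$ such that $R:=2^{-J-1}$ satisfies $R<r^\theta\le2R$. For $i\ge0$ let $v_i\in\mathcal G_j$ be given by \eqref{Pb} for the radius $2^{-i}$, and put $v_{-1}:=0$. The functions
$$E_i:=D(\widetilde u-v_{i-1}),\qquad V_i:=D(v_i-v_{i-1})=E_i-E_{i+1}$$
satisfy
\begin{equation}\label{pieces}
\N_\rho(E_i)+\N_\rho(V_i)\le C2^{-ib}\omega(2^i\rho),\qquad D\widetilde u=E_0=\sum_{i=0}^IV_i+E_{I+1}\quad\text{for every }I\ge0 .
\end{equation}
We expand the factors of $(D\widetilde u)^k$ one after the other. The first factor is expanded with $I=J$. In each resulting term $V_{i_1}E_0^{k-1}$, the second factor is expanded with $I=J-i_1$, and so on. A term is not expanded further once a factor $E_{I+1}$ has appeared. The outcome is
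$$(D\widetilde u)^k=G_k+H_k,\qquad G_k:=\sum_{i_1+\dots+i_k\le J}V_{i_1}\cdots V_{i_k}.$$
Here $H_k$ is a sum of at most $k(J+1)^k$ products of $k$ factors of the type $V_i$ or $E_i$, and in each product the indices add up to exactly $J+1$.

For $\lambda_1,\lambda_2\ge1$ and $\rho\le1$, multiplying out shows that
$$\omega(\lambda_1\rho)\,\omega(\lambda_2\rho)\le3\rho^\alpha\omega(\lambda_1\lambda_2\rho).$$
Since $k\ge2$, it follows from \eqref{pieces} that the norm $\N_\rho$ of each product in $H_k$ is at most
$$C\rho^\alpha R^b\omega(\rho/R)\le C\big(R^{b-\alpha}\rho^{2\alpha}+R^{b-\tau}\rho^\tau\big)\le Cr^{b'}\big((\rho/r)^{2\alpha}+(\rho/r)^\tau\big)\le Cr^{b'}\omega(\rho/r).$$
Here, by the choice of $\theta$ and $\eta$,
$$b':=\theta(b-\alpha)+2\alpha=\theta(b-\tau)+\tau=b+\frac{\alpha(\tau-b)}{\tau-\alpha}\ge b+4\eta .$$
Put $G:=\sum_k\widetilde c_kG_k$ and $H:=H_0+\sum_k\widetilde c_kH_k$. We have $(J+1)^m\le Cr^{-\eta}$ and $\N_\rho(H_0)\le C\rho^{m\alpha}\le C\rho^\tau$. In view of \eqref{param} and $\|G+H\|_Y\le C$, we conclude that
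\begin{equation}\label{Hest}
\N_\rho(H)\le Cr^{b+3\eta}\omega(\rho/r)\ \text{ for }\rho\le1,\qquad\|H\|_Y+\|G\|_Y\le Cr^{b+3\eta-\tau}.
\end{equation}

\emph{Step 2: The linear correction.} We have $TG\in\mathcal G_{j+1}$. By \eqref{T} and \eqref{expand}, the function $w:=\widetilde u-TG\in W_0^{s,2}(\Omega)$ satisfies
$$L_Aw=\widetilde f-f_G+\dv_AH\ \text{ in }\Omega'',\qquad\|Dw\|_Y+\|f_G\|_{L^\infty}\le Cr^{b+3\eta-\tau}.$$
By \eqref{Hest}, $\|H\|_{B_\rho(x_0)}\le Cr^{b+3\eta}(\rho/r)^\tau$ for all $\rho\ge r$, including $\rho\ge1$. Since $\tau<2s$, Lemma \ref{morrey}(ii) and \eqref{param} give
\begin{equation}\label{resw}
\Res^*(w;B_\rho(x_0))\le C\rho^\beta+Cr^{b+3\eta}(\rho/r)^\tau\le Cr^{b+3\eta}(\rho/r)^\tau\quad\text{for }r\le\rho\le4r_0 .
\end{equation}
For $\rho\ge4r_0$ we have $\Res(w;B_\rho(x_0))\le C[w]\le Cr^{b+3\eta-\tau}$. Hence Proposition \ref{key} applies with $M=Cr^{b+3\eta-2s}$. It provides a vector $a$ with
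\begin{equation}\label{aest}
|a|\le Cr^{b+\eta-\tau},\qquad S(w-a\cdot F;B_\rho(x_0))\le Cr^{b+\eta}(\rho/r)^\tau\quad\text{for }r\le\rho\le1 .
\end{equation}

\emph{Step 3: Conclusion.} Let $v:=TG+\chi\,a\cdot F\in\mathcal G_{j+1}$, so that $\widetilde u-v=w-a\cdot F$ in $\Omega''$. By \eqref{resf}, we have $\Res^*(a\cdot F;B_{4\rho}(x_0))\le C|a|\rho^{2s}$. Thus Lemma \ref{morrey}(i), \eqref{resw} and \eqref{aest} yield
$$\N_\rho(D(\widetilde u-v))\le Cr^{b+\eta}(\rho/r)^\tau\quad\text{for }r\le\rho\le r_0 .$$
The same bound holds for $r_0<\rho\le1$, because $\|D(\widetilde u-v)\|_Y\le\|Dw\|_Y+C|a|$ by Lemma \ref{global}. For $\rho<r$ we use $\N_\rho\le(\rho/r)^\alpha\N_r$. This proves \eqref{Pb} with $b+\eta$ in place of $b$.
\end{proof}

\section{Harmonic coordinates for VMO coefficients}\label{coord}

In this section $s>1/2$, so that affine functions belong to $\mathcal W$.

\begin{lem}\label{affine}
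Let $1<\beta<2s$. There are $\kappa\in(0,\frac18)$, $\delta>0$ and $C$, depending only on $n,s,\Lambda,\beta$, with the following property. Let $B\subset\Omega$ be a ball of radius $r$ such that the mean oscillation of $A$ over $B\times B$ is at most $\delta$. Then for every $w\in\mathcal W$ there is an affine function $\ell$ with
$$r|\nabla\ell|\le C\big(S(w;B)+\Res(w;B)\big),\qquad S(w-\ell;\kappa B)\le\tfrac14\kappa^\beta S(w;B)+C\Res(w;B).$$
\end{lem}

\begin{proof}
By \eqref{split} and scaling, it suffices to treat $h$ with $L_Ah=0$ in $B_1$ and $S(h;B_1)\le1$. Fix $\beta'\in(\beta,2s)$. We claim that there is a constant $C_*$ such that for every $\varepsilon>0$ and all small enough $\delta$, there is $h_*$ with
$$\|h_*\|_{C^{1,\beta'-1}(B_{1/8})}\le C_*,\qquad|h-h_*|\le\varepsilon\ \text{ in }B_{1/8}.$$
To see this, consider any sequence $(A_k,h_k)$ as above whose mean oscillations tend to zero. Let $\widetilde A_k$ equal $A_k$ in $B_1\times B_1$ and the mean of $A_k$ over $B_1\times B_1$ elsewhere. Let $\zeta\in C_c^\infty(B_{1/2})$ equal one in $B_{3/8}$. By Theorem \ref{DG}, $\zeta h_k$ is bounded in $W^{s,2}(\R^n)\cap C^{\alpha_0}(\R^n)$. Moreover, $L_{\widetilde A_k}(\zeta h_k)=f_k$ in $B_{1/4}$ with $|f_k|\le C$, since only pairs with $|x-y|\ge1/8$ are affected by the two modifications.

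Along a subsequence, $\widetilde A_k$ converges almost everywhere to a constant in $[\Lambda^{-1},\Lambda]$, and $\zeta h_k$ converges uniformly and weakly in $W^{s,2}(\R^n)$ to some $h_*$. In the limit, $|h_*|\le C$ in $\R^n$ and $|(-\Delta)^sh_*|\le C$ in $B_{1/4}$. For $s\ne1/2$ such functions are bounded in $C^{2s}(B_{1/8})$ by \cite[Theorem 1.1]{RS}. This proves the claim.

Now take $\varepsilon=\kappa^{\beta'}$ and let $\ell$ be the first-order Taylor polynomial of $h_*$ at $0$. Then $|h-\ell|\le\kappa^{\beta'}+C|y|^{\beta'}$ in $B_{1/8}$. Hence $S(h-\ell;B_\kappa)\le C\kappa^{\beta'}$, which is at most $\frac14\kappa^\beta$ for small $\kappa$.
\end{proof}

Let $A$ be VMO in $\Omega$, and fix $z\in\Omega$ and $R_1>0$ with $B_{2R_1}(z)\Subset\Omega$. For maps with values in $\R^n$, the quantities $S$ and $\Res$ denote the maximum over the components. Matrices carry the corresponding operator norm.

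\begin{lem}\label{idres}
The function $\varpi(r):=\sup\{\sigma^{-1}\Res(\id;B_\sigma(x))\mid\sigma\le r,\ x\in B_{R_1}(z)\}$ tends to zero as $r\to0$.
\end{lem}

\begin{proof}
Rescale $B_\sigma(x)$ to $B_1$. Let $\ell$ be a coordinate function and $\varphi\in W_0^{s,2}(B_1)$. Then $\int D\ell\,D\varphi\,d\nu=0$, as one sees by fixing $x-y$ and integrating in $y$ first. We may therefore subtract from $A$ its mean $\overline A$ over $B_L\times B_L$, where $L\ge2$. This gives
$$|\E(\ell,\varphi)|\le C[\varphi]\bigg(\Big(\int_{B_L}\int_{B_L}\frac{|A-\overline A|^2}{|x-y|^{n+2s-2}}\,dydx\Big)^{1/2}+L^{1-2s}\bigg).$$
The second term is small for large $L$. For fixed $L$, the first term tends to zero with $\sigma$, uniformly in the center. Indeed, $A$ is bounded, its mean oscillation tends to zero, and the weight is integrable.
\end{proof}

\begin{prop}\label{chart}
There are a ball $B_*\Subset\Omega$ with center $z$ and a map $X\in\mathcal W^n$ with $L_AX=0$ in $B_*$ such that the following holds.
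\begin{enumerate}[label=(\roman*)]
\item For $x_0\in B_*$ and small $r>0$ there is an affine map $P$ with $S(P\circ X-\id;B_r(x_0))\le\varepsilon(r)\,r$, where $\varepsilon(r)\to0$ as $r\to0$, uniformly in $x_0$.
\item For every $\eta\in(0,1)$ there is $C$ with $C^{-1}|x-y|^{1+\eta}\le|X(x)-X(y)|\le C|x-y|^{1-\eta}$ for all $x,y\in B_*$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Lemma \ref{affine} with $\beta=s+\frac12$. Let $R\le R_1/2$ be small, in particular so small that the lemma applies to all balls below. Let $X$ be the part $h$ in the splitting \eqref{split} of $\id$ on $B_{2R}(z)$. Fix $x_0\in B_R(z)$ and put $r_j:=\kappa^jR$. We construct invertible affine maps $P_j$, starting with $P_0=\id$, and consider
$$e_j:=r_j^{-1}S(P_j\circ X-\id;B_{r_j}(x_0)).$$
By \eqref{split}, $e_0\le C\varpi(2R)$. The residual of $P_j\circ X-\id$ on $B_{r_j}(x_0)$ is at most $\varpi(r_j)r_j$. Hence Lemma \ref{affine} gives an affine map $\ell_j$ with
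$$\|\nabla\ell_j\|\le C(e_j+\varpi(r_j)),\qquad S(P_j\circ X-\id-\ell_j;B_{r_{j+1}}(x_0))\le\big(\tfrac14e_j+C\varpi(r_j)\big)r_{j+1}.$$
As long as $\|\nabla\ell_j\|\le\frac12$, we put $P_{j+1}:=(\id+\ell_j)^{-1}\circ P_j$. Then
$$P_{j+1}\circ X-\id=(I+\nabla\ell_j)^{-1}(P_j\circ X-\id-\ell_j),\qquad\text{so that}\quad e_{j+1}\le\tfrac12e_j+C\varpi(r_j).$$
By induction, $e_j\le C\varpi(2R)$, so for small $R$ the construction never stops. By Lemma \ref{idres}, $e_j$ and $\nabla\ell_j$ tend to zero uniformly in $x_0$. This proves (i). It also shows that for every $\eta>0$,
\begin{equation}\label{drift}
\|\nabla P_j\|+\|(\nabla P_j)^{-1}\|\le C_\eta r_j^{-\eta}.
\end{equation}

Theorem \ref{DG}, applied to $P_j\circ X-x_0$, gives $[P_j\circ X-\id]_{C^{\alpha_0}(B_{r_j/2}(x_0))}\le Cr_j^{1-\alpha_0}$. Together with the smallness of $e_j$, for small $R$ this implies $|P_j\circ X-\id|\le r_{j+1}/8$ in $B_{r_j/2}(x_0)$. For $r_{j+1}/2\le|y-x_0|<r_j/2$ we deduce that
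$$|\nabla P_j\,(X(y)-X(x_0))-(y-x_0)|\le\tfrac12|y-x_0| .$$
In view of \eqref{drift}, (ii) holds with $B_*:=B_{R/4}(z)$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{improve}, for the least $j$ with $b:=\alpha+j\eta>t$ the space $\mathcal G_j$ approximates to order $b$ at every $x_0\in\Omega'$. Let $\F$ be spanned by $\mathcal G_j$ and the constants. By \eqref{trees}, this space does not depend on $\Phi$, $f$, $u$ or $x_0$. For $r\le r_0$, \eqref{Pb} gives $v\in\mathcal G_j$ with
$$\osc_{B_\rho(x_0)}(u-v)\le Cr^b(\rho/r)^\tau\le Cr^t(\rho/r)^{2s}\quad\text{for }r\le\rho\le r_0 .$$
It remains to add the constant $u(x_0)-v(x_0)$ to $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let the $g_i$ be given by Proposition \ref{key} with $\eta:=(2s-t)/2$.

(i) Extend $f$ by zero. Only centers $x\in B_2$ contribute to the seminorm. For $r\le1$ put
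$$M(x,r)^p:=\sum_{j\ge0,\ 2^jr\le8}\ \dashint_{B_{2^jr}(x)}|f|^p\,dy,\qquad\text{so that}\quad\int_{\R^n}M(x,r)^p\,dx\le C\log(2/r)\|f\|_{L^p}^p .$$
By \eqref{resf}, $\Res(u;B_\rho(x))\le CM(x,r)\rho^{2s}$ for all $\rho\ge r$. Let $a$ be given by Proposition \ref{key}. Since $L_A(u-a\cdot F)=f-a\cdot g$ in $\Omega$, Lemma \ref{Lp} on $B_{2r}(x)$ yields
\begin{equation}\label{pointwise}
\Big(\dashint_{B_r(x)}|u-a\cdot F|^p\,dy\Big)^{1/p}\le Cr^{2s-\eta}M(x,r).
\end{equation}
Hence $[u]_{W^{t,p}_\F(\R^n)}^p\le C\|f\|_{L^p}^p\int_0^1r^{\eta p-1}\log(2/r)\,dr\le C\|f\|_{L^p}^p$.

(ii) Define $M$ with $(|f|+\|u\|_{W^{s,2}(\R^n)})\mathbf 1_\Omega$ in place of $f$, and let $x\in\Omega'$ and $r\le r_0$. Then $\Res(\chi u;B_\rho(x))\le CM(x,r)\rho^{2s}$ for $\rho\ge r$. For $\rho\le4r_0$ this follows from \eqref{cut} and \eqref{resf}, and for larger $\rho$ from $[\chi u]\le C\|u\|_{W^{s,2}(\R^n)}$. Thus \eqref{pointwise} holds again, and we integrate as before. For $r>r_0$ we take $v=0$ and bound $\|u\|_{L^p(\Omega')}$ by applying Lemma \ref{Lp} to $\chi u$ on balls of radius $r_0$.
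\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $X$ and $B_*$ be given by Proposition \ref{chart}. Part (i) follows from that proposition and the invariance of domain. We turn to (ii).

\emph{Step 1: Reduction to the linear equation.} Under our assumptions, \cite[Theorem 1.1]{NowakVMO} states that $u\in W^{\widetilde t,\widetilde p}_{loc}(U)$ whenever
$$\widetilde p>2,\qquad s\le\widetilde t<\min\Big\{2s\Big(1-\frac1{\widetilde p}\Big),1-\frac{2-2s}{\widetilde p}\Big\},\qquad f\in L_{loc}^{\frac{n\widetilde p}{n+(2s-\widetilde t)\widetilde p}}(U).$$
Since $2sp>n$, we have $\frac{2np}{n+2sp}<p$. Hence we may take $\widetilde p=2p$ and some $\widetilde t>s$. The function $\Psi(\xi):=\Phi(\xi)-c_1\xi$ satisfies $|\Psi(\xi)|\le C\min\{\xi^2,|\xi|\}$. By H\"older's inequality, for $\sigma\le1$,
$$\int_{B_\sigma(x)}\frac{|Du|^2}{|x-y|^{n+2s}}\,dy\le C\Big(\int_{B_\sigma(x)}\frac{|Du|^{2p}}{|x-y|^{n+2p\widetilde t}}\,dy\Big)^{1/p}.$$
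It follows that $x\mapsto\int_{\R^n}|\Psi(\pm Du)||x-y|^{-n-2s}dy$ belongs to $L^p_{loc}(U)$. By Fubini's theorem, the part of \eqref{weak} that contains $\Psi$ can be moved to the right-hand side. So we may assume that $L_Au=f\in L^p_{loc}(U)$.

\emph{Step 2: Excess decay.} Fix $\beta\in(1,2s)$ and an open set $U'\Subset U$, and let $\kappa$ be given by Lemma \ref{affine}. Put
$$\Exc_X(B):=\inf\{S(u-\ell\circ X;B)\mid\ell\text{ affine}\}.$$
Let $B=B_r(x)$ with $x\in U'$ and $r$ small. For an affine function $\ell_0$, the function $w:=u-\ell_0\circ X$ has the same residual on $B$ as $u$. Let $\ell$ be given by Lemma \ref{affine} for $w$, and let $P$ be given by Proposition \ref{chart}(i). Then
$$S(\ell\circ P\circ X-\ell;\kappa B)\le C|\nabla\ell|\,\varepsilon(r)\,r\le C\varepsilon(r)\big(S(w;B)+\Res(u;B)\big).$$
Taking the infimum over $\ell_0$ and using \eqref{resf}, for all small $r$ we obtain
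$$\Exc_X(B_{\kappa r}(x))\le\tfrac12\kappa^\beta\Exc_X(B_r(x))+Cr^{2s}\Big(\dashint_{B_r(x)}|f|^p\,dy\Big)^{1/p}.$$
We take the $L^p(U')$ norm in $x$ and iterate, which gives $\|\Exc_X(B_r(\cdot))\|_{L^p(U')}\le Cr^\beta$. Next, we apply Lemma \ref{morrey} with $q=p$ to $u-\ell\circ X$. It shows that $u$ is continuous and that for small $r$,
\begin{equation}\label{oscest}
\|o_r\|_{L^p(U')}\le Cr^\beta,\qquad\text{where}\quad o_r(x):=\inf_{\ell\text{ affine}}\ \osc_{B_r(x)}(u-\ell\circ X).
\end{equation}

\emph{Step 3: Change of variables.} Let $\widehat u:=u\circ X^{-1}$, let $\mathcal K\subset X(U')$ be compact and let $\eta>0$ be small. For small $h\in\R^n$ put $r:=C|h|^{1/(1+\eta)}$ with $C$ large. By Proposition \ref{chart}(ii), for $\xi\in\mathcal K$ the points $X^{-1}(\xi\pm h)$ lie in $B_{r/2}(X^{-1}(\xi))\subset U'$. Second differences annihilate affine functions, so that
$$|\widehat u(\xi+h)+\widehat u(\xi-h)-2\widehat u(\xi)|\le2o_r(x)\quad\text{for all }x\in B_{r/2}(X^{-1}(\xi)).$$
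We average the $p$-th power in $x$ and integrate in $\xi$. Since $|X(B_{r/2}(x))|\le Cr^{n(1-\eta)}$, Fubini's theorem and \eqref{oscest} give
$$\int_{\mathcal K}|\widehat u(\xi+h)+\widehat u(\xi-h)-2\widehat u(\xi)|^p\,d\xi\le Cr^{-n\eta}\|o_r\|_{L^p(U')}^p\le C|h|^{\frac{\beta p-n\eta}{1+\eta}} .$$
By the characterization of Besov spaces through second differences \cite{Triebel}, we get $\widehat u\in W^{t,p}_{loc}(X(U'))$ for all $t<\frac{\beta-n\eta/p}{1+\eta}$. Since $\beta<2s$, $\eta>0$ and $U'$ are arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
After a translation we may assume that $0\in\Omega'$.

(i) Let $\dim\F=N$ and let $\varphi_0,\dots,\varphi_N\in C_c^\infty(B_1)$ be orthonormal in $L^2$. For each $r$ there is a unit vector $a$ such that $u:=r^{2s-n/q}\sum_ia_i\varphi_i(\cdot/r)$ is orthogonal to $\F$ in $L^2(B_r)$. The norms $\|u\|_{W^{s,2}(\R^n)}$ and $\|(-\Delta)^su\|_{L^q(\R^n)}$ stay bounded as $r\to0$. On the other hand, $\|u-v\|_{L^\infty(B_r)}\ge cr^{2s-n/q}$ for all $v\in\F$.

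(ii) Given $N$, let $\vartheta_0,\dots,\vartheta_N\in C^\infty(S^{n-1})$ be orthonormal in $L^2(S^{n-1})$ with mean zero. For $\tau\in(s,2s)$ put $u_j(x):=|x|^\tau\vartheta_j(x/|x|)$, so that $u_j\in\mathcal W$. For $h\in L^\infty(S^{n-1},\R^{N+1})$ we consider the symmetric and $0$-homogeneous coefficient
$$A(x,y):=1+b(x,y)+b(y,x),\qquad b(x,y):=\mathbf 1_{\{|y|>2|x|\}}\sum_ih_i\Big(\frac x{|x|}\Big)\vartheta_i\Big(\frac y{|y|}\Big).$$
For $|x|=1$ and $|y|>2$ we have $|x-y|^{-n-2s}=|y|^{-n-2s}+O(|y|^{-n-2s-1})$. Using the properties of the $\vartheta_i$ in the leading term, for $|x|=1$ we find
$$p.v.\int_{\R^n}A(x,y)\frac{u_j(x)-u_j(y)}{|x-y|^{n+2s}}\,dy=G_j(x)-\frac{2^{\tau-2s}}{2s-\tau}\,h_j(x)+(\mathcal Rh)_j(x).$$
Here $G_j$ is the value of the integral for $A\equiv1$, and $\mathcal R$ is a linear operator on $L^\infty$. Both are bounded uniformly in $\tau$. For $\tau$ close to $2s$, a Neumann series gives $h$ with $\|h\|_{L^\infty}\le C(2s-\tau)$ for which the right-hand side vanishes for all $j$. In particular, we can arrange that $A\in\mathcal L_0(\Lambda)$.

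By homogeneity, $\E(u_j,\varphi)=0$ for all $\varphi\in C_c^\infty(\R^n\setminus\{0\})$. Since $n>2s$, a point has zero capacity, so $L_Au_j=0$ in every ball. After a cutoff far away from $\Omega$, the $u_j$ become weak solutions in $\Omega$ with bounded data. If $\dim\F\le N$, then for each $r$ some combination $u=\sum_ja_ju_j$ with $|a|=1$ is orthogonal to $\F$ in $L^2(B_r)$. It satisfies $\|u-v\|_{L^\infty(B_r)}\ge cr^\tau$ for all $v\in\F$. Hence for every $t>\tau$, the estimate \eqref{mainest} requires $\dim\F>N$.
\end{proof}

\end{document}
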